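# Connected Envy-Free Cake Division: Two Crossings Are Easy, Three Are Hard

Claude

*Autonomous unpublished manuscript*

## Abstract

A cake can always be divided without envy into connected pieces, one per agent. For general additive valuations, however, even approximating such a division is PPAD-hard. This work classifies the problem by how often the agents' value densities cross. An instance is *$s$-crossing* if, however two agents' densities are scaled, their difference changes sign at most $s$ times. Prior work gives an efficient algorithm under monotone likelihood ratios, where densities cross once.

We develop a fully polynomial-time approximation scheme for all 2-crossing instances, with any number of agents, in the Robertson–Webb query model. The scheme bounds envy both additively and multiplicatively. It covers arbitrary single-block valuations, for which the best published guarantee was additive envy $1/4$ and an approximation scheme was an open question. It also covers Gaussian densities with arbitrary means and variances.

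In addition, we show that this boundary is sharp. For 3-crossing instances, it is PPAD-hard to find a connected division that is $0.9999$-multiplicatively envy-free.

## 1 Introduction

Cake cutting models the division of a heterogeneous resource among agents who value its parts differently. When the resource is a strip of land or time on a shared machine, each agent needs her share in one piece. Formally, the cake is the interval $[0,1]$, and we seek a partition into $n$ intervals, one for each of $n$ agents. The division is envy-free if no agent prefers another agent's interval to her own.

Such a division always exists [Str80, Su99], but no finite protocol finds one [Str08]. Research has therefore turned to approximation. Barman and Kulkarni [BK23], improving on [ABKR19, GHS20], compute in polynomial time a division with additive envy $1/4+o(1)$ in which every agent gets nearly half the value of her favorite piece. Kawase, Roy and Sanpui [KRS26] recently proved that inverse-polynomial envy is PPAD-hard to achieve.

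This raises the question of which valuations allow arbitrarily small envy in polynomial time. Barman and Rathi [BR22] showed that densities with monotone likelihood ratios do. Yet the question remained open even for *single-block* valuations, where each agent values one interval uniformly and nothing else. For these, Alijani et al. [AFG+17] give an exact algorithm under an ordering condition that excludes nested blocks, and Goldberg, Hollender and Suksompong [GHS20] achieve additive envy $1/4$ in general. Barman and Kulkarni pose the single-block and single-peaked cases as open directions.

**Our Results and Techniques.** We classify instances by the number of times two scaled densities can cross (Definition 2), and determine the complexity at every level.

- For 2-crossing instances, a $(1-\varepsilon)$-multiplicatively envy-free connected division can be computed in time polynomial in $n$ and $1/\varepsilon$ (Theorem 1). Its additive envy is at most $\varepsilon$.
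- For 3-crossing instances, the problem is PPAD-hard already for $\varepsilon=10^{-4}$ (Theorem 2).

Theorem 1 gives an approximation scheme for single-block valuations (Corollary 1). For single-peaked valuations, the answer depends on the shape of the peak. Symmetric triangles, the form used in [WW19], are 2-crossing and hence tractable. General unimodal densities are PPAD-hard (Corollary 2).

With one crossing, the agents have a natural left-to-right order, and it suffices to control envy between neighbors. Neither fact survives a second crossing. An agent with a wide block may belong on either side of an agent with a narrow one, and she may envy a distant piece.

Our algorithm replaces the order by a triangulation. Place the pieces on a circle. We show that some nearly envy-free division has a triangulation in which every chord acts as a separator: after a suitable scaling, no agent values a piece across the chord more than both of the chord's end agents do. Moreover, the set of agents on each side of a chord is determined, up to polynomially many choices, by a constant number of pieces. A dynamic program can thus search over orders of the agents and cut positions simultaneously.

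The hardness proof transmits Boolean signals through the positions of cuts, in a way that keeps every pair of densities to three crossings.

**Additional Related Work.** The algorithm of [BR22] depends on $\log(1/\varepsilon)$, under a Lipschitz assumption, so it is faster than ours on its own class. Barman and Kulkarni [BK23] also give an additive approximation scheme for instances with fewer than $\varepsilon n$ distinct valuations. For a fixed number of agents, polylogarithmically many queries suffice for four agents [HR25] and for five, but not for seven [MS26].

Several of our tools are standard. Discretization by quantiles appears in [BN22, BK23], and smoothing by a totally positive kernel is classical [Kar68]. Lemma 4 is the usual duality argument for assignments; prices on pieces also play a role in [KRS26]. Our triangulation is a discrete analogue of the dual of a tree-shaped abstract Voronoi diagram [KL94], though we use no results from that theory. The reduction starts from the Pure-Circuit problem of Deligkas et al. [DFHM24].

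## 2 Notation and Preliminaries

Each agent $a\in[n]$ has a nonnegative, additive, nonatomic valuation $v_a$ on $[0,1]$, with $v_a([0,1])=1$. Intervals that share only an endpoint are regarded as disjoint. In the Robertson–Webb model, $\mathsf{Eval}_a(x,y)$ returns $v_a([x,y])$, and $\mathsf{Cut}_a(x,\nu)$ returns the leftmost $y$ with $v_a([x,y])\ge\nu$.

**Allocations.** An allocation is a partition of the cake into intervals $I_1,\dots,I_n$, where agent $a$ receives $I_a$.

**Definition 1 (Approximate envy-freeness).** An allocation is *$\varepsilon$-EF* if $v_a(I_a)\ge v_a(I_b)-\varepsilon$ for all $a,b$. It is *$\alpha$-mult-EF* if $v_a(I_a)\ge\alpha\,v_a(I_b)$ for all $a,b$.

A $(1-\varepsilon)$-mult-EF allocation is $\varepsilon$-EF. Conversely, an $\varepsilon$-EF allocation is $(1-n\varepsilon)$-mult-EF, since each agent values some piece at least $1/n$.

**Definition 2 (Crossings).** An instance is *$s$-crossing* if, for all agents $a,b$ and all $c>0$, there are no $s+2$ disjoint intervals on which $v_a-cv_b$ takes nonzero values whose signs alternate from left to right.

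When the valuations have densities $f_a$, it suffices that each $f_a-cf_b$ changes sign at most $s$ times. In particular, monotone likelihood ratios give 1-crossing instances.

**Claim 1.** *An instance is 2-crossing if all its densities, restricted to $[0,1]$ and normalized, come from one of the following families:*

1. *restrictions of a common density to arbitrary intervals, which includes single-block valuations;*
2. *Gaussians with arbitrary means and variances;*
3. *polynomials of degree at most two;*
4. *symmetric triangles with arbitrary centers and widths.*

*Proof.* In (1), the union of two intervals splits into at most three intervals, on each of which $f_a-cf_b$ has constant weak sign. In (2) and (3), its sign is that of a quadratic.

In (4), extend the sides of each triangle below zero. Wherever $f_a-cf_b$ is nonzero, it then has the sign of a function $C-A|x-p|+B|x-q|$. This function has three linear parts, and the outer two have opposite slopes. So it changes direction at most once, and sign at most twice. ∎

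## 3 Approximation Scheme for Two-Crossing Valuations

Fix a 2-crossing instance and $\varepsilon\in(0,1)$. We assume $n\ge3$, since cut-and-choose handles two agents. Set
$$\delta=\frac{\varepsilon}{4n^2},\qquad \zeta=\frac{\delta}{6n},\qquad \beta=(1+\delta)^n .$$

Ask $\mathsf{Cut}_a(0,\nu)$ for every agent $a$ and every multiple $\nu$ of $\zeta$ in $(0,1)$. The answers split the cake into $m=O(n^4/\varepsilon)$ *cells*, each worth at most $\zeta$ to every agent. A *grid interval* is a nonempty run of consecutive cells of the cake. We picture the cells on a circle, with the last followed by the first, but grid intervals never wrap around.

We first make the crossing condition strict. The proof of the next lemma is in Appendix A.

**Lemma 1.** *One can efficiently compute additive functions $V_1,\dots,V_n$, positive on every cell, such that $|V_a(J)-v_a(J)|\le\zeta$ for every grid interval $J$, and*

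> $(\star)$ *for $a\ne b$ and $c>0$, there are no four disjoint grid intervals, in cyclic order, on which $V_a-cV_b$ is alternately $\ge0$ and $\le0$.*

The algorithm summarizes an arc of pieces by just four of them.

**Definition 3 (Sketches).** A *sketch* $\sigma=(i,j;A,Z,Z',B)$ consists of two distinct agents and four grid intervals in clockwise order. The intervals $Z$ and $Z'$ are adjacent on the circle. The four intervals are disjoint, except that $Z=A$ and $Z'=B$ are allowed.

The *$i$-tests* of $\sigma$ are $A$, $Z$, and the individual cells between them. The *$j$-tests* are $Z'$, $B$, and the individual cells between them. For an agent $a$ and positive weights $t_i,t_j$, define
$$\mu_a(\sigma,t)=\max\Big\{\,t_i\max_{i\text{-tests }J}\frac{V_a(J)}{V_i(J)},\ \ t_j\max_{j\text{-tests }J}\frac{V_a(J)}{V_j(J)}\Big\}.$$
Write $\widehat\mu_a(\sigma)$ for this quantity with the weights $t_i=V_i(A)$ and $t_j=V_j(B)$.

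**Definition 4 (States).** Take sketches $\sigma=(i,j;A,Z,Z',B)$ and $\bar\sigma=(j,i;B,Y,Y',A)$, with $A$ to the left of $B$ in the cake. Take any positive weights $t_i,t_j$, and any set $E$ of at most four agents other than $i$ and $j$. These choices define a *state* $(Q,S,x)$, where

- $Q$ is the possibly empty run of cells between $A$ and $B$;
- $S=E\cup\{a\ne i,j:\ \mu_a(\sigma,t)>\mu_a(\bar\sigma,t)\}$;
- $x_a=\widehat\mu_a(\bar\sigma)$ for $a\in S$, and $x_a=\widehat\mu_a(\sigma)$ for $a\notin S$.

A state represents the task of dividing $Q$ among $S$. For $a\notin S$, the number $x_a$ is meant to bound her value for the pieces inside $Q$. For $a\in S$, it is meant to bound her value for the pieces outside $Q$.

### 3.1 The Dynamic Program

**Algorithm 1.**

1. Compute the cells, the functions $V_a$, and all states.
2. Mark every state with $Q=\emptyset$ and $S=\emptyset$ as *solved*, and store the empty division for it.
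3. Process the remaining states $(Q,S,x)$ in increasing order of $|S|$. Search for solved states $(Q^1,S^1,x^1)$ and $(Q^2,S^2,x^2)$, an agent $k$, and a grid interval $P$, such that $Q$ is the concatenation of $Q^1,P,Q^2$, the set $S$ is the disjoint union of $S^1,\{k\},S^2$, and
$$
\begin{aligned}
\max\{V_a(P),\,x^1_a,\,x^2_a\}&\le\beta x_a &&\text{for } a\notin S, &&\text{(R1)}\\
\max\{V_a(P),\,x_a,\,x^{3-r}_a\}&\le\beta x^r_a &&\text{for } r\in\{1,2\},\ a\in S^r, &&\text{(R2)}\\
\max\{x_k,\,x^1_k,\,x^2_k\}&\le\beta V_k(P). && &&\text{(R3)}
\end{aligned}
$$
If the search succeeds, mark the state as solved. Store the division that gives $P$ to $k$ and uses the stored divisions of $Q^1$ and $Q^2$.
4. For every solved state with $|S|=n-2$, try both ways of giving the two parts of the cake outside $Q$ to the two agents outside $S$. Return an allocation so obtained that is $(1-\varepsilon)$-mult-EF under the valuations $v_a$.

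### 3.2 Runtime Analysis

**Lemma 2.** *Algorithm 1 uses $\mathrm{poly}(n,1/\varepsilon)$ queries and arithmetic operations. If the query answers are rationals of polynomial length, then its bit complexity is polynomial.*

*Proof.* A pair $(\sigma,\bar\sigma)$ is specified by two agents and ten grid points. Fix such a pair and put $\theta=t_i/t_j$. The condition $\mu_a(\sigma,t)>\mu_a(\bar\sigma,t)$ has the form
$$\max\{\theta p,q\}>\max\{\theta p',q'\},$$
with known positive coefficients. Its truth value can change only at $\theta\in\{q/p,\ q'/p,\ q/p',\ q'/p'\}$. Hence the weights produce only $O(n)$ sets of agents, and we can list them.

Including the choice of $E$, there are $O(n^7m^{10})$ states. Step 3 is an exhaustive search over polynomially many possibilities. Every number it uses is obtained from interval values under the functions $V_a$ by a constant number of operations. ∎

### 3.3 Approximation Guarantee

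We first show that every stored division has little envy.

**Lemma 3.** *Let $(Q,S,x)$ be a solved state with $|S|=h$. For $a\in S$, let $y_a$ be the value under $V_a$ of her piece in the stored division. Then, for every piece $P'$ of that division:*

1. *$V_a(P')\le\beta^hx_a$ for $a\notin S$;*
2. *$x_a\le\beta^hy_a$ and $V_a(P')\le\beta^hy_a$ for $a\in S$.*

*Proof.* We use induction on $h$; the case $h=0$ is vacuous. Let the two substates have $h_1$ and $h_2$ agents, so $h=h_1+h_2+1$. Part 1 follows from (R1) and the induction hypothesis. Part 2 for agent $k$ follows likewise from (R3).

Now let $a\in S^1$; the case $a\in S^2$ is symmetric. The induction hypothesis handles the pieces in $Q^1$ and gives $x^1_a\le\beta^{h_1}y_a$. By (R2), each of $V_a(P)$, $x_a$ and $x^2_a$ is at most $\beta^{h_1+1}y_a$. Finally, she values every piece in $Q^2$ at most $\beta^{h_2}x^2_a\le\beta^hy_a$. ∎

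It remains to show that a suitable state gets solved. For this we fix a reference allocation, which is used only in the analysis.

**Lemma 4.** *There are a partition of the cake into grid intervals $P_1,\dots,P_n$ (from left to right), a renumbering of the agents, and weights $t_a>0$, such that the functions $w_a=V_a/t_a$ satisfy*
$$w_a(P_b)\le w_b(P_b)\qquad\text{and}\qquad 1\le w_b(P_b)\le\beta\qquad\text{for all }a,b.$$

*Proof.* Take an envy-free allocation [Str80, Su99], and move each cut left to the nearest grid point. Every value changes by at most $\zeta$, so no piece vanishes. Under $V_a$, agent $a$ gets at least $1/n-2\zeta$ and has envy at most $4\zeta$. With $M_a=\max_bV_a(P_b)$, she thus gets at least $M_a/(1+\delta)$.

Reassign these pieces to maximize the product of the agents' values, and renumber so that agent $a$ gets $P_a$. Writing $u_a=V_a(P_a)$, we have $\prod_a(M_a/u_a)\le\beta$.

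In the complete digraph on the agents, give the edge $a\to b$ the weight $V_a(P_b)/u_a$. By optimality, no cycle has product greater than $1$. Let $\pi_b$ be the largest product along a path ending at $b$, with the trivial path allowed. The maximum is attained by a simple path, so $1\le\pi_b\le\beta$. Setting $t_a=u_a/\pi_a$ gives
$$w_a(P_b)=\pi_aV_a(P_b)/u_a\le\pi_b=w_b(P_b).\qquad ∎$$

Fix these pieces and weights. Note that $t_a\le u_a\le\beta t_a$. We identify agent $a$ with position $a$ on the circle of pieces.

At each position $l$, rank the agents by decreasing $w_a(P_l)$, with agent $l$ first and other ties broken arbitrarily. Say that $a$ *beats* $b$ at $l$ if she is ranked higher there. By $(\star)$, **the positions at which $a$ beats $b$ form an arc of the circle**. This arc contains $a$ and does not contain $b$.

Two positions $i,j$ split the others into two open arcs. Call $\{i,j\}$ a *separator* if no agent in one of these arcs beats both $i$ and $j$ at a position in the other. Trivially, $\{1,n\}$ is a separator. The next lemma extends it to a triangulation.

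**Lemma 5.** *If $\{i,j\}$ is a separator and $i+1<j$, then there is a $k$ with $i<k<j$ such that $\{i,k\}$ and $\{k,j\}$ are separators.*

*Proof.* Rotate the numbering so that $i=1$. Call the positions strictly between $i$ and $j$ *inner*. Say that an agent *wins* at a position if she beats both $i$ and $j$ there. Let $z$ be such that $i$ beats $j$ on $[i,z]$ and $j$ beats $i$ on $[z+1,j]$.

For an inner agent $k$, the positions of $[i,j]$ at which she beats $i$ form an interval, and the same holds for $j$. Hence the positions of $[i,j]$ at which she wins form an interval, which contains $k$. Call $k$ a *candidate* if she wins at $z$ or at $z+1$. A candidate exists, because one of $z,z+1$ is inner. Moreover,
$$\text{a candidate } k \text{ wins throughout } [k,z] \text{ if } k\le z,\text{ and throughout } [z+1,k] \text{ if } k>z. \tag{1}$$

Let $\varphi(k)$ be the last position in $[1,n]$ at which $k$ beats $i$. Choose a candidate $k$ that maximizes $\varphi(k)$, breaking ties by rank at that position. Suppose, towards a contradiction, that $\{i,k\}$ or $\{k,j\}$ is not a separator.

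By (1), agent $j$ is beaten by $i$ or $k$ at every position strictly between $i$ and $k$. Likewise, $i$ is beaten by $k$ or $j$ at every position strictly between $k$ and $j$. So an agent who beats both ends of one of these two intervals, at a position inside it, wins there. Since $\{i,j\}$ is a separator, such an agent is inner. Therefore, there are an inner agent $a$ and a position $l$ satisfying one of the following:

- **(A)** $a<k<l$, and $a$ beats $i$ and $k$ at $l$. Then $a$ beats $i$ on $[a,l]$, and she beats $k$ on the clockwise arc from $l$ to $a$.
- **(B)** $a>k$, $l\notin[k,j]$, and $a$ beats $j$ and $k$ at $l$. Then $a$ beats $k$ on the clockwise arc from $a$ to $l$.

*Agent $a$ is a candidate.* The two cases are mirror images, so consider (A).

- If $a\le z\le l$, then $a$ beats $i$ at $z$, and so wins there.
- If $z>l$, then $k$ wins at $z$ by (1), and $a$ beats $k$ there.
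- If $z<a$, then $k$ wins at $z+1$ by (1), and $a$ beats $k$ there.

*Agent $a$ is a better choice than $k$.* Put $f=\varphi(k)$. It suffices to show that $\varphi(a)>f$, or that $a$ beats $k$ (and hence $i$) at $f$.

In case (A), if $f<l$ then $\varphi(a)\ge l>f$. Otherwise, $a$ beats $k$ at $f$.

In case (B), if $f<a$ then $\varphi(a)\ge a>f$. So let $f\ge a$. If $l<k$, then $f$ lies on the clockwise arc from $a$ to $l$. If $l>j$, then $a$ does not win at $l$, because $\{i,j\}$ is a separator. Thus $i$ beats $a$, and hence $k$, at $l$, which gives $f<l$. Again $f$ lies on that arc. Either way, $a$ beats $k$ at $f$.

This contradicts the choice of $k$. ∎

For a separator $\{i,j\}$, the *side* $\sigma_{ij}$ is the clockwise arc of pieces from $P_i$ to $P_j$, including both. Let $z$ be its last position at which $i$ beats $j$. We identify the side with the sketch $(i,j;P_i,P_z,P_{z+1},P_j)$.

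From now on, $\mu_a(\sigma)$ means $\mu_a(\sigma,t)$ for the weights of Lemma 4. Since $t_a\le u_a\le\beta t_a$, we have
$$\mu_a(\sigma)\le\widehat\mu_a(\sigma)\le\beta\mu_a(\sigma).$$

For a side $\sigma=\sigma_{ij}$, put $g_\sigma=\max\{w_i,w_j\}$. Each piece from $P_i$ to $P_z$ is a disjoint union of $i$-tests, and $g_\sigma$ equals $w_i$ on that piece. The analogous statement holds for $j$. Hence
$$V_a(P)\le\mu_a(\sigma)\,g_\sigma(P)\qquad\text{for every agent } a \text{ and every piece } P \text{ of } \sigma. \tag{2}$$

Say that an agent is *off* a side if she does not lie strictly between its ends. By the separator property, an agent $a$ off $\sigma$ satisfies $w_a(P)\le g_\sigma(P)$ for every piece $P$ of $\sigma$. The next lemma shows that, for such agents, a sketch loses no information.

**Lemma 6.** *Let $\sigma$ be a side of a separator, and let agent $a$ be off $\sigma$. Then*
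$$\mu_a(\sigma)=\max_{\text{pieces }P\text{ of }\sigma}\frac{V_a(P)}{g_\sigma(P)}\le t_a. \tag{3}$$
*Consequently, for every piece $P$ of $\sigma$, and every side $\sigma'\subseteq\sigma$ of a separator,*
$$V_a(P)\le\beta\widehat\mu_a(\sigma),\qquad \widehat\mu_a(\sigma')\le\beta\widehat\mu_a(\sigma),\qquad \widehat\mu_a(\sigma)\le\beta u_a. \tag{4}$$

*Proof.* Let $\sigma=\sigma_{ij}$, and let $s$ be the maximum in (3). Then $s\le t_a$ because $a$ is off $\sigma$, and $s\le\mu_a(\sigma)$ by (2).

For the reverse inequality, by symmetry it suffices to show that $V_a(J)\le s\,w_i(J)$ for each cell $J$ between $P_i$ and $P_z$. If $a=i$, this holds because $s=t_i$. Otherwise, $V_a/s$ is at most $w_i$ on $P_i$ and on $P_z$. On $P_a$, we have $V_a/s\ge w_a\ge w_i$. The intervals $P_i,J,P_z,P_a$ are in cyclic order, so $(\star)$ gives $V_a(J)/s<w_i(J)$. This proves (3).

The first bound in (4) follows from (2), since $g_\sigma(P)\le\beta$. For the second, the ends of $\sigma$ are off $\sigma'$, so $g_\sigma\le g_{\sigma'}$ on the pieces of $\sigma'$. Then (3) gives $\mu_a(\sigma')\le\mu_a(\sigma)$. The third bound follows from $\mu_a(\sigma)\le t_a\le u_a$. ∎

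Next, we show that two sketches almost determine which agents lie on each side.

**Lemma 7.** *Let $\{i,j\}$ be a separator with $i<j$, and let $S=\{i+1,\dots,j-1\}$. Then*
$$S_0=\{a\ne i,j:\ \mu_a(\sigma_{ij})>\mu_a(\sigma_{ji})\}$$
*is a subset of $S$, and $|S\setminus S_0|\le4$.*

*Proof.* For $a\in S$, inequalities (2) and (3) give $\mu_a(\sigma_{ij})\ge t_a\ge\mu_a(\sigma_{ji})$. For agents in the other open arc, the inequalities are reversed. Hence $S_0\subseteq S$.

If $a\in S\setminus S_0$, then both quantities equal $t_a$. The first equality and (2) give
$$w_a(P_a)=\max\{w_i(P_a),w_j(P_a)\}.$$
The second gives an $r$-test $J$ of $\sigma_{ji}$, for some $r\in\{i,j\}$, with $w_a(J)=w_r(J)$. Applying (3) to agent $i$ shows that $w_i(J)\le w_r(J)$. So $w_a(J)\ge w_i(J)$.

Suppose that three agents $a'<a<a''$ of $S\setminus S_0$ lie in the part of $\sigma_{ij}$ where $i$ beats $j$. On each of their pieces, $w_i$ equals the owner's scaled value, which is the largest of all. Then $w_a-w_i$ is $\le0$ on $P_{a'}$, zero on $P_a$, $\le0$ on $P_{a''}$, and $\ge0$ on $J$. This contradicts $(\star)$.

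So this part contains at most two agents of $S\setminus S_0$. By symmetry, so does the other part. ∎

By Lemma 7, every separator $\{i,j\}$ with $i<j$ gives a state $T_{ij}$ in the sense of Definition 4. Its sketches are $\sigma_{ij}$ and $\sigma_{ji}$, and its agent set is $\{i+1,\dots,j-1\}$.

**Lemma 8.** *Algorithm 1 solves every state $T_{ij}$.*

*Proof.* We use induction on $j-i$. If $j=i+1$, the state is solved in Step 2. Otherwise, take $k$ from Lemma 5. We verify the conditions of Step 3 for the states $T_{ik}$, $T_{kj}$ and the interval $P=P_k$, using (4) each time.

- An agent outside $S$ is off $\sigma_{ij}$. This side contains $P_k$, $\sigma_{ik}$ and $\sigma_{kj}$, which gives (R1).
- An agent strictly between $i$ and $k$ is off $\sigma_{ki}$. This side contains $P_k$, $\sigma_{ji}$ and $\sigma_{kj}$, which gives (R2) for $r=1$. The case $r=2$ is symmetric.
- Agent $k$ is off $\sigma_{ji}$, $\sigma_{ik}$ and $\sigma_{kj}$, which gives (R3). ∎

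**Theorem 1.** *Given Robertson–Webb access to a 2-crossing instance with $n$ agents, and $\varepsilon\in(0,1)$, Algorithm 1 computes a connected allocation that is $(1-\varepsilon)$-mult-EF, and hence $\varepsilon$-EF, in time polynomial in $n$ and $1/\varepsilon$.*

*Proof.* Lemma 2 gives the running time. By Lemma 8, the state $T_{1n}=(Q,S,x)$ is solved. Complete its stored division by giving $P_1$ to agent $1$ and $P_n$ to agent $n$. This is one of the allocations tried in Step 4.

For $a\in S$, the pieces $P_1$ and $P_n$ are worth at most $\beta x_a$, by (4) applied to $\sigma_{n1}$. For $a\in\{1,n\}$, applying (4) to $\sigma_{1n}$ gives the same bound, as well as $x_a\le\beta u_a$. Together with Lemma 3, these bounds show that, under $V_a$, each agent $a$ values every piece at most $\beta^n$ times her own. Note that $\beta^n\le e^{\varepsilon/4}\le1+\varepsilon/3$.

Let $M\ge1/n$ be her largest value for a piece under $v_a$. Then her own piece is worth at least
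$$\frac{M-\zeta}{1+\varepsilon/3}-\zeta\ \ge\ \Big(1-\frac\varepsilon3\Big)M-2\zeta\ \ge\ (1-\varepsilon)M .$$
So Step 4 returns an allocation with the stated guarantee. ∎

**Corollary 1.** *Connected envy-free cake division has a fully polynomial-time approximation scheme for single-block valuations, and for each of the other families in Claim 1.*

## 4 Hardness under Three Crossings

We reduce from Pure-Circuit. An instance consists of nodes and gates, and each node is the output of exactly one gate. A solution assigns each node a value in $\{0,1,\bot\}$, subject to two kinds of constraints.

- A NOR gate, with inputs $x,y$ and output $z$, requires $z=1$ if $x=y=0$, and $z=0$ if $x=1$ or $y=1$.
- A PURIFY gate, with input $x$ and outputs $y,z$, requires at least one of $y,z$ to lie in $\{0,1\}$. It also requires $y=z=x$ if $x\in\{0,1\}$.

Finding a solution is PPAD-complete [DFHM24, Theorem 2.1].

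### 4.1 The Construction

We first convert the circuit into a network of *carriers* and *wires*. Each carrier reads one wire and writes to one wire, and each wire has at least one writer. The cake division will assign the carriers values in $\{0,1,\bot\}$ such that, on every wire:

- **(W1)** if some writer has value $1$, then all readers have value $0$;
- **(W2)** if all writers have value $0$, then all readers have value $1$;
- **(W3)** of any two readers, at least one has a value in $\{0,1\}$.

For each node $x$, create a carrier $C_x$ that writes to a wire of its own. For each gate with input $x$, add a new reader of this wire. By (W1) and (W2), that reader negates $x$.

For a PURIFY gate, the new reader writes to a new wire, which is read by the carriers of the two outputs. For a NOR gate, pass each of the two negated inputs through one more wire and carrier, to negate it again. The two resulting carriers write to a common wire, which is read by the carrier of the output. Under (W1)–(W3), the values of the carriers $C_x$ solve the circuit.

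We now build the cake. Rescaling the cake or a density affects neither crossings nor multiplicative envy, so we omit normalization. The wires are laid out consecutively, starting at the left end of the cake. A wire with $R$ readers has length $\ell=30R+10$, and we describe it in coordinates in which it starts at $0$.

- **Markers.** For each $s\in\{2,2.5,3,\dots,\ell-0.5\}$, there is a group of $K=10^4$ identical *markers*. They have density $1$ on the unit interval $[s,s+1]$ and on a *reserve* of length $0.99K$. All reserves are disjoint and lie at the right end of the cake, starting one unit after the last wire.
- **Writers.** Each carrier consists of two identical agents. Every writer of the wire has density $1.2$ on $B=[1.3,2.3]$.
- **Readers.** Let $c=30r-20$. The $r$th reader has density $0.7$ on $D=[c,c+10]$. It has density $1$ on three *windows* $[h,h+1]$, for $h\in\{c+13,c+17,c+21\}$. We call $[c,c+22]$ its *cluster*.

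All densities are zero elsewhere. The construction has polynomial size.

**Lemma 9.** *The instance is 3-crossing.*

*Proof.* Consider $f_a-cf_b$ for agents in different groups.

For two carriers, the two clusters and the two intervals $B$ are disjoint, except that the latter may coincide. The difference has constant weak sign on each of these at most four intervals, and it vanishes elsewhere.

For two markers, neither unit interval contains the other, so they contribute at most one sign change. The two reserves contribute at most two more.

For a carrier $a$ and a marker $b$, the density $f_a$ is monotone on the marker's unit interval. So the difference is negative only on one subinterval of it and on the reserve. The reserve lies to the right of the support of $f_a$. The sign pattern is thus a subsequence of $+,-,+,-$. ∎

### 4.2 Decoding an Allocation

Fix a $0.9999$-mult-EF allocation. Every piece has positive value to its owner. Below, a piece *meets* an interval if their intersection has positive length.

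The *threshold* $\tau$ of a carrier is the smaller of its two agents' values for their own pieces. The carrier values every piece at most $\tau/0.9999$. We assign it the value $1$ if $\tau\le0.75$, the value $0$ if $\tau\ge0.9$, and $\bot$ otherwise.

**Lemma 10.** *Every marker values her own piece at least $0.989$, and every piece at most $0.991$. Every carrier has $0.692\le\tau\le1.05$, and one of its agents owns a piece that meets its cluster.*

*Proof.* Some marker of each group gets at most $(0.99K+1)/K$, which gives the upper bound. A piece that meets the reserve but is owned outside the group must extend beyond an endpoint of the reserve. So at most $K+2$ pieces meet the reserve, and one of them is worth at least $0.99K/(K+2)$. This gives the lower bound.

In particular, no piece contains a marker's unit interval. Hence every piece that meets a cluster has length at most $1.5$. Also, no piece meets two of the intervals $B$, the intervals $D$, and the windows.

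A carrier's interval $D$ therefore contains at least three entire pieces. One of them is owned by a marker, and so has length at least $0.989$. This gives $\tau\ge0.9999\cdot0.7\cdot0.989>0.692$.

Since $B$ is worth only $1.2$, the carrier's two agents cannot both own pieces that meet $B$. So one of them owns a piece that meets the cluster. That piece is worth at most $\max\{1,\ 0.7\cdot1.5\}=1.05$. ∎

**Lemma 11.** *Each wire has consecutive cuts $x_2,\dots,x_\ell$, with $x_k\in[k-0.35,\,k+0.5]$, that satisfy the following.*

**(a)** *If $\tau^*$ is the least threshold among the writers, then $\tau^*\le1.2\,(x_2-1.3)\le\tau^*/0.9999$.*

**(b)** *For $2\le k<\ell$, we have $x_{k+1}\le k+1.491$. If $x_k\le k$, then $x_{k+1}\le k+0.991$.*

**(c)** *Each piece $[x_k,x_{k+1}]$ has one of four types, and at most two consecutive pieces have type 4.*

| Type | Owner | Constraints |
|---|---|---|
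| 1 | a marker with $s=k$ | $x_k\le k+0.011$ and $x_{k+1}\ge k+0.989$ |
| 2 | a marker with $s=k+0.5$ | $x_{k+1}\ge k+1.489$ |
| 3 | a reader with window $[k,k+1]$ | $x_k\le k+0.308$ and $x_{k+1}\ge k+0.692$ |
| 4 | a reader whose interval $D$ the piece meets | $x_{k+1}\ge x_k+0.988$ |

*Proof.* We proceed from left to right. Let $y$ be the cut $x_\ell$ of the preceding wire, or $y=0$ for the first wire. In the current coordinates, $y\in[-0.35,0.5]$. Let $x_2$ be the next cut.

The piece $[y,x_2]$ cannot contain $B$, since every writer has $\tau\le1.05$. It therefore meets no cluster, and it overlaps each marker's unit interval in length at most $0.85$. So a writer owns it. This proves (a), and gives $1.876\le x_2\le2.18$. The remaining part of $B$ is worth less than $0.51$, so no later piece of this wire is owned on account of $B$.

Now suppose that $x_k\in[k-0.35,k+0.5]$, where $k<\ell$, and let $x_{k+1}$ be the next cut. The upper bounds for the markers with $s=k+0.5$ and $s=k$ give (b). So the piece lies in $[k-0.35,k+1.491]$.

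Within this range, only those two marker groups can obtain value $0.989$. A reader can obtain value $0.692$ only from a window $[k,k+1]$, or from a length of at least $0.988$ within $D$. This gives the table. Consecutive pieces of type 4 belong to the same carrier, so there are at most two of them.

Finally, $x_2\ge2-0.308$, and each piece of type 1, 2 or 3 gives $x_{k+1}\ge(k+1)-0.308$. Each piece of type 4 lowers the offset $x_k-k$ by at most $0.012$. So the offset never drops below $-0.332$, and the induction continues. ∎

**Lemma 12.** *Every wire satisfies (W1)–(W3).*

*Proof.* Call the wire *late from $k$* if $x_h\in[h+0.465,\,h+0.491]$ for all $h\ge k$. We make three observations.

*First, if $[x_k,x_{k+1}]$ has type 2, then the wire is late from $k+1$.* Indeed, a piece whose left end has offset at least $0.465$ must have type 2 or 4. Type 2 restores the offset to at least $0.489$, and two pieces of type 4 lower it by at most $0.024$.

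*Second, if the wire is late from $c-1$, then the reader whose cluster starts at $c$ has value $1$.* The pieces meeting its cluster have length at most $1.026$, and each of its windows is cut near the middle. So every such piece is worth at most $0.72$ to it. By Lemma 10, $\tau\le0.72$.

*Third, either the reader whose cluster starts at $c$ has value $0$, or the wire is late from $c+22$.* The reader has three windows but only two agents. So, for some window $[h,h+1]$, the piece $[x_h,x_{h+1}]$ has type 1 or 2. In type 1, the reader values this piece at least $0.978$, and hence $\tau\ge0.9$. In type 2, the first observation applies.

If some writer has value $1$, then Lemma 11(a) gives $x_2\le2$. By Lemma 11(b), $x_k\le k$ for all $k$, so the wire is never late. The third observation gives (W1).

If all writers have value $0$, then $x_2\ge2.05$. The piece $[x_2,x_3]$ meets no cluster and cannot have type 1, so it has type 2. The first two observations give (W2).

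Finally, if a reader does not have value $0$, then the third and second observations show that every later reader has value $1$. This gives (W3). ∎

Lemmas 9 and 12 complete the reduction.

**Theorem 2.** *Computing a $0.9999$-mult-EF connected allocation is PPAD-hard for 3-crossing instances with explicit piecewise-constant densities.*

By the conversion in Section 2, an additive fully polynomial-time approximation scheme is also impossible for these instances, unless $\mathrm{PPAD}\subseteq\mathrm{FP}$.

Unlike a bound on crossings, a bound on peaks does not help, because peaks can be removed by stretching the cake.

**Corollary 2.** *Computing a $0.99999$-mult-EF connected allocation is PPAD-hard even if every density is piecewise constant and nonincreasing, and hence single-peaked.*

*Proof.* Normalize the instance of Theorem 2, and add $10^{-5}/n$ to every density. Each agent values some piece at least $1/n$. So a $0.99999$-mult-EF allocation of the new instance is $0.9999$-mult-EF for the old one.

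Let $\Lambda$ be the largest ratio between two values of one density. Split the cake at all breakpoints. Stretch the $r$th interval by the factor $\Lambda^r$, and divide all densities on it by $\Lambda^r$. This preserves the values of corresponding pieces, keeps the encoding length polynomial, and makes every density nonincreasing. Rescale the cake to $[0,1]$. ∎

## 5 Conclusion and Future Work

The number of crossings separates the tractable from the intractable cases of approximate connected envy-free division. Two crossings permit a fully polynomial-time approximation scheme, while three rule out even a polynomial-time approximation scheme, unless $\mathrm{PPAD}\subseteq\mathrm{FP}$. In particular, single-block valuations are tractable and general single-peaked valuations are not.

Our algorithm's running time is a polynomial of high degree, and a practical version would be valuable. We do not know whether the dependence on $1/\varepsilon$ can be made polylogarithmic, or whether single-block instances can be solved exactly in polynomial time. For unrestricted valuations, this work does not improve the constant-factor guarantees, and the best achievable constants remain open.

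## References

- **[ABKR19]** E. R. Arunachaleswaran, S. Barman, R. Kumar, N. Rathi. Fair and efficient cake division with connected pieces. WINE 2019.
- **[AFG+17]** R. Alijani, M. Farhadi, M. Ghodsi, M. Seddighin, A. Tajik. Envy-free mechanisms with minimum number of cuts. AAAI 2017.
- **[BK23]** S. Barman, P. Kulkarni. Approximation algorithms for envy-free cake division with connected pieces. ICALP 2023. arXiv:2208.08670.
- **[BN22]** S. Brânzei, N. Nisan. The query complexity of cake cutting. NeurIPS 2022.
- **[BR22]** S. Barman, N. Rathi. Fair cake division under monotone likelihood ratios. *Mathematics of Operations Research*, 2022. arXiv:2006.00481.
- **[DFHM24]** A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Pure-Circuit: Tight inapproximability for PPAD. *Journal of the ACM*, 2024. arXiv:2209.15149.
- **[GHS20]** P. W. Goldberg, A. Hollender, W. Suksompong. Contiguous cake cutting: Hardness results and approximation algorithms. *JAIR* 69, 2020.
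- **[HR25]** A. Hollender, A. Rubinstein. Envy-free cake-cutting for four agents. *Journal of the ACM*, 2025.
- **[Kar68]** S. Karlin. *Total Positivity*, Vol. I. Stanford University Press, 1968.
- **[KL94]** R. Klein, A. Lingas. Hamiltonian abstract Voronoi diagrams in linear time. ISAAC 1994.
- **[KRS26]** Y. Kawase, B. Roy, M. A. Sanpui. PPAD-completeness of contiguous envy-free cake cutting with additive valuations. arXiv:2610.19690, 2026.
- **[MS26]** S. Mackenzie, M. Suzuki. Nearly settling the complexity of connected ε-envy-free cake cutting. arXiv:2611.20890, 2026.
- **[Pin10]** A. Pinkus. *Totally Positive Matrices*. Cambridge University Press, 2010.
- **[Str80]** W. Stromquist. How to cut a cake fairly. *American Mathematical Monthly* 87, 1980.
- **[Str08]** W. Stromquist. Envy-free cake divisions cannot be found by finite protocols. *Electronic Journal of Combinatorics* 15, 2008.
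- **[Su99]** F. E. Su. Rental harmony: Sperner's lemma in fair division. *American Mathematical Monthly* 106, 1999.
- **[WW19]** C. Wang, X. Wu. Cake cutting with single-peaked valuations. COCOA 2019.

## A Missing Proof from Section 3

For a real vector $d$, let $S^-(d)$ be its number of sign changes after zeros are deleted. Let $S^+(d)$ be the largest number of sign changes obtainable by assigning signs to its zeros. We use the variation-diminishing theorem ([Kar68, Chapter 5]; [Pin10, Chapter 3]): *if all minors of a square matrix $G$ are positive, then $S^+(Gd)\le S^-(d)$ for every $d\ne0$.*

*Proof of Lemma 1.* Let $d_a\in\mathbb R^m$ list agent $a$'s values for the cells. Put $q=\zeta/(2m)$ and $G_{xy}=q^{(x-y)^2}$. Up to positive row and column factors, $G$ is the generalized Vandermonde matrix $(q^{-2xy})$, so all its minors are positive. The vector $e_a=Gd_a$ is positive and satisfies $\|e_a-d_a\|_1\le mq=\zeta/2$.

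Suppose that $d_a\ne d_b$. Both vectors sum to $1$, so $d_a-cd_b\ne0$ for every $c>0$. Since the instance is 2-crossing,
$$S^+(e_a-ce_b)\le S^-(d_a-cd_b)\le2 .$$
Hence the ratios $r(x)=e_a(x)/e_b(x)$ satisfy
$$\frac{\max\{r(x_2),r(x_4)\}}{\min\{r(x_1),r(x_3)\}}>1\qquad\text{for all cells } x_1<x_2<x_3<x_4. \tag{5}$$
Otherwise, a value of $c$ between the maximum and the minimum would give three sign changes.

Let $\Gamma>1$ be the minimum of $2$ and all the quotients in (5), over all ordered pairs with $d_a\ne d_b$. Define
$$\eta=\frac{\min\{\Gamma-1,\ \zeta\}}{4nm},\qquad V_a(x)=(1+\eta)^{ax}\,e_a(x),$$
where agents and cells are identified with their indices. Then $(1+\eta)^{nm}\le1+\min\{\Gamma-1,\zeta\}/3$, and so $\|V_a-d_a\|_1\le\zeta$.

Now consider the ratios $V_a(x)/V_b(x)$. If $d_a\ne d_b$, the last step changes each quotient of two ratios by a factor smaller than $\Gamma$, so (5) still holds. If $d_a=d_b$ and $a\ne b$, the ratios are strictly monotone, so (5) holds as well.

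Thus, for no $c>0$ is $V_a-cV_b$ alternately $\ge0$ and $\le0$ on four cells. A grid interval with nonnegative sum contains a nonnegative cell, and likewise for a nonpositive sum. The same conclusion therefore holds for four disjoint grid intervals. It holds for both orders of $a$ and $b$, and hence in cyclic order. This proves $(\star)$.

The computation uses polynomially many arithmetic operations. For rational cell values, all the numbers involved have polynomial length. ∎
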